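\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\exend}{\hfill $\Diamond$}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Hilbert irreducibility along linear recurrences]
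{On Hilbert irreducibility of density one\\ along linear recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Hilbert's irreducibility theorem remains true when the parameters are
  confined to linear recurrence sequences, but the general results only
  provide arithmetic progressions of good indices. We show that almost
  all indices are good. The bad ones lie in cut and project sets with
  compact windows in the profinite integers, and we prove that these
  windows have measure zero. Consequently, the indices for which a monic
  polynomial with recurrent coefficients has a root in a given number
  field consist of finitely many progressions, on each of which a
  recurrence supplies the root, and a set of Banach density zero. In
  particular, Pisot's $d$th root conjecture has a version for index sets
  of positive density. No dominant root is required. We also remove the
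  Generalised Riemann Hypothesis from the density one theorem of
  Bary-Soroker, Garzoni and Matei.
\end{abstract}

\maketitle

\section{Introduction}

Much is known about algebraic equations whose coefficients are linear
recurrences. Zannier \cite{Z00} proved Pisot's conjecture that a
recurrence which consists of $d$th powers in a number field is the $d$th
power of a recurrence, and Ferretti and Zannier \cite{FZ} extended this
to general monic equations. Behind these results lies an irreducibility
theorem \cite[Thm.~1]{Z10}. Let $\alpha_1,\dots,\alpha_g$ be
multiplicatively independent elements of a number field $k$, and let
$f(s,t_1,\dots,t_g,X)$ be a polynomial over $k$ that stays absolutely
irreducible when the $t_i$ are replaced by their powers. Then
\begin{equation}\label{eq:spec}
   f(n,\alpha_1^{n},\dots,\alpha_g^{n},X)
\end{equation}
is irreducible over $k$ for all $n$ in some arithmetic progression.

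One expects only finitely many exceptional $n$. Results of this strength
are available for a single exponential parameter \cite{Debes}, and under
dominant root hypotheses via the subspace theorem \cite{CZ98,CZ02}. In
general, however, even the following question has remained open, to the
best of our knowledge: \emph{does the set of $n$ for which
\eqref{eq:spec} is reducible have density zero?} This includes the case
of $X^2-u(n)$, that is, of the squares in a recurrence $u$. The closest
results with density one are those of Bary-Soroker and Garzoni
\cite{BG}, for random walks on linear algebraic groups without toric
quotients, and of Bary-Soroker, Garzoni and Matei \cite{BGM}. The latter
treat $f(a_1^{n_1},\dots,a_g^{n_g},X)$ with integers $a_i$ and
\emph{independent} exponents $n_i$, under the Generalised Riemann
Hypothesis (GRH).

In this paper, we answer the question affirmatively and unconditionally.
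Our point of view is that of Baake, Huck and Strungaru \cite{BHS} on
weak model sets. They enclose an irregular compact window in regular
approximations of almost the same measure, calculate with those, and use
uniform bounds to pass to the limit. The indices $n$ for which
\eqref{eq:spec} has a root modulo almost every prime form a cut and
project set with a compact window in $\Zh$. Zannier's method shows, in
effect, that this window has no interior. That says nothing about
density, as the visible lattice points illustrate
\cite[Sec.~3]{BHS}. We prove that the window has measure zero
(Theorem~\ref{thm:window}), by testing it against a suitable sequence of
averages over residue classes.

From there, we obtain irreducibility outside a set of Banach density
zero (Corollary~\ref{coro:HIT}) and a description, up to such a set, of
the solvable indices for any monic equation with recurrent coefficients
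(Theorem~\ref{thm:recurrence}). In particular, a recurrence that is a
$d$th power on a set of positive upper Banach density is the $d$th power
of a recurrence along a progression (Corollary~\ref{coro:Pisot}).
Finally, we prove the density one statement of \cite{BGM} without GRH
(Theorem~\ref{thm:split}).

The device of finding a bad torsion point by counting over finite
fields, and of turning it into a residue class of indices by Kummer
theory, is due to Zannier \cite{Z00,Z10}. What we add is the
simultaneous use of about $\log y$ translates of such points for the
primes up to $y$, together with the passage from the resulting averages
to the measure of the window.

\section{Preliminaries and background}\label{sec:prelim}

Let $H=\Zh^{r}$, with normalised Haar measure $\theta$ and with $\ZZ^r$
as a dense subgroup. A \emph{cell} is a coset of $qH$ for some integer
$q\geqslant 1$. A compact \emph{window} $W\subseteq H$ defines the cut
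and project set $W\cap\ZZ^r$. The \emph{upper Banach density} of
$T\subseteq\ZZ^r$ is
\[
   \limsup_{N\to\infty}\; \sup_{a\in\ZZ^r}\;
   N^{-r} \card\bigl(T\cap(a+[1,N]^r)\bigr),
\]
and we call $T$ \emph{null} if it vanishes. The approximation from
outside that drives \cite[Fact~4 and Prop.~5]{BHS} takes the following
form here.

\begin{fact}\label{fact:window}
  Let $W\subseteq H$ be compact.
  \begin{itemize}
  \item[$(1)$] The upper Banach density of $W\cap\ZZ^r$ is at most
    $\theta(W)$.
  \item[$(2)$] If there is a $c>0$ with
    $\theta(W\cap C)\leqslant(1-c)\,\theta(C)$ for all cells $C$, then
    $\theta(W)=0$.
  \item[$(3)$] If $(F_i)$ is a bounded sequence in $L^2(H)$ with
    $\int_C F_i \dd\theta\to\theta(C)$ for all cells $C$, then
    $\int_W F_i\dd\theta\to\theta(W)$.
  \end{itemize}
\end{fact}

\begin{proof}
  The sets $W_q=W+q!\,H$ are finite disjoint unions of cells and
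  decrease to $W$, so $\theta(W_q)\to\theta(W)$. The set $W_q\cap\ZZ^r$
  is periodic with density $\theta(W_q)$, which gives (1). In (2),
  summation over the cells of $W_q$ yields
  $\theta(W)\leqslant(1-c)\,\theta(W_q)$, and we let $q\to\infty$. For
  (3), the claim holds with $W_q$ in place of $W$, while the two
  integrals differ by at most
  $\|F_i\|_2\,\theta(W_q\setminus W)^{1/2}$.
\end{proof}

Throughout, $k\subset\Qb$ is a number field, $\mu_\ell$ is the group of
$\ell$th roots of unity, and $k_\ell=k(\mu_\ell)$. We fix
$g\geqslant1$ and variables $s$ and $t=(t_1,\dots,t_g)$. Products and
powers of $g$-tuples are taken componentwise. The ring
\[
   \cR \,=\, \bigcup_{e\geqslant 1}\Qb\bigl[s,t^{\pm 1/e}\bigr]
\]
is integrally closed, and its field of fractions is called $\Omega$. A
polynomial $f(s,t,X)$ is irreducible over $\Omega$ precisely when
$f(s,t^e,X)$ is irreducible over $\Qb(s,t)$ for all $e\geqslant1$. This
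is the pull-back condition of \cite{Z10}.

\begin{definition}
  A monic polynomial over a field is \emph{deranged} if it is separable
  and its Galois group contains a derangement, that is, an element which
  moves every root. A monic $f\in k[s,t^{\pm1}][X]$ of degree
  $d\geqslant2$ is \emph{stable} if it is irreducible over $\Omega$ and
  has the same Galois group over $k(s,t)$ as over $\Omega$.
\end{definition}

A stable polynomial is deranged, by Jordan's theorem on transitive
groups. Stability is preserved by the substitutions $s\mapsto a+qs$ and
$t\mapsto\xi t$ with $a\in k$, $q\in k^\times$ and
$\xi\in(k^\times)^g$, as they extend to automorphisms of $\Omega$. Over
a finite field, `deranged' means separable and without a root. A monic
polynomial over a number field with a deranged reduction at some prime
is itself deranged, as one sees from the Frobenius element.

Given a stable $f$ and some $\alpha\in(k^\times)^g$, choose a finite set
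$S$ of primes of $k$ such that the $\alpha_i$ are $S$-units and the
coefficients of $f$ are $S$-integers. Let $\cP$ be the set of primes
$v\notin S$ whose norm is a rational prime $p_v$. For $x\in\Zh$, the
point $(x,\alpha^x)$ is well defined over the residue field $\FF_v$, and
depends only on $x \bmod p_v(p_v-1)$. Hence,
\begin{equation}\label{eq:window}
   W(f,\alpha) \,=\, \bigl\{x\in\Zh \mid f(x,\alpha^x,X)
   \text{ has a root in $\FF_v$ for all } v\in\cP \bigr\}
\end{equation}
is compact. Since $f$ is monic, $W(f,\alpha)$ contains every $n\in\ZZ$
for which $f(n,\alpha^n,X)$ has a root in $k$.

We need two standard tools, whose short proofs we include.

\begin{fact}\label{fact:Kummer}
  If $\alpha_1,\dots,\alpha_g\in k^\times$ are multiplicatively
  independent, there is an integer $B\geqslant 1$ such that, for all
  $\ell$ coprime to $B$, the map
  $\sigma\mapsto\sigma(\alpha^{1/\ell})/\alpha^{1/\ell}$ is an
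  isomorphism from $\Gal(k_\ell(\alpha^{1/\ell})/k_\ell)$ onto
  $\mu_\ell^{g}$.
\end{fact}

\begin{proof}
  The elements of $k^\times$ with a positive power in
  $\langle\alpha_1,\dots,\alpha_g\rangle$ form a group of $S$-units, in
  which $\langle\alpha_1,\dots,\alpha_g\rangle$ has finite index $B$.
  The number of roots of unity in $k$ divides $B$. If our injective map
  is not onto, its image is killed by a character of prime order
  $p\mid\ell$. Then some $\gamma=\prod_i\alpha_i^{n_i}$, with not all
  $n_i$ divisible by $p$, has a $p$th root in $k_\ell$. It has none in
  $k$, as $p\nmid B$. This root thus generates an extension of degree
  $p$, which is normal because $k_\ell/k$ is Abelian. This forces
  $\mu_p\subset k$ and $p\mid B$, a contradiction.
\end{proof}

\begin{fact}\label{fact:curve}
  Let $p>d$ be prime, and let $h\in\FF_p[s,X]$ be monic of degree $d$ in
  $X$ and of degree at most $D\geqslant 1$ in $s$. If $h(\tau,X)$ is
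  deranged for one $\tau\in\FF_p$, it is deranged for at least
  $p/d!-O_d(D\sqrt{p}\,)$ values of $\tau$.
\end{fact}

\begin{proof}
  The splitting field of $h$ over $\FF_p(s)$ is Galois of degree
  dividing $d!$, and is tamely ramified at $O_d(D)$ places. Its genus is
  thus $O_d(D)$. The Frobenius class of the given point consists of
  derangements, and acts on the constant field as the $p$th power map.
  By Chebotarev's theorem for function fields \cite[Prop.~6.4.8]{FJ}, it
  is the Frobenius class of at least $p/d!-O_d(D\sqrt{p}\,)$ places of
  degree one. Discard infinity and the $O_d(D)$ zeros of the
  discriminant.
\end{proof}

Over number fields, we need Chebotarev's theorem in the range of
Linnik's theorem. Possible exceptional zeros can be avoided by a choice
of scales, as in the work of Maier \cite{Maier}. Let $D_L$ denote the
absolute value of the discriminant of $L$.

\begin{lemma}\label{lem:Cheb}
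  For each $N$, there are a number $A\geqslant1$ and an unbounded set
  $\cQ$ of positive reals with the following property. Let $Q\in\cQ$ and
  $y=Q^A$, let $L/K$ be a Galois extension with
  $1<[L:\QQ]\leqslant N$ and $D_L\leqslant Q$, and let $E$ be a union of
  conjugacy classes of $\Gal(L/K)$. Then at least
  $\frac34\frac{\card(E)}{[L:K]}\Li(y)$ unramified primes of $K$ of norm
  at most $y$ have their Frobenius class in $E$.
\end{lemma}

\begin{proof}
  By Page's theorem \cite[Cor.~11.10]{MV}, there is an absolute $c>0$
  such that, for $Q\geqslant3$, the $L$-functions of the real primitive
  characters of conductor at most $Q$ have altogether at most one zero
  in $(1-2c/\log Q,1)$. Call $Q$ regular if they have none in
  $(1-c/\log Q,1)$. If $Q_0$ is not regular because of a zero $\beta$,
  define $Q>Q_0$ by $\beta=1-c/\log Q$. Page's theorem shows that $Q$ is
  regular. So, there are arbitrarily large regular $Q$.

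  Put $m=[L:\QQ]$. By Stark's result \cite[Lemma~8]{Stark}, a real zero
  $\beta<1$ of $\zeta_L$ with $\beta\geqslant 1-1/(4\,m!\log D_L)$ is a
  zero of the zeta function of a quadratic subfield. For regular $Q$,
  all real zeros $\beta<1$ of $\zeta_L$ therefore satisfy
  $\beta\leqslant1-c'/\log Q$, with $c'=\min\{c,1/(4\,N!)\}$.

  Thorner and Zaman \cite[Thm.~1.1]{TZ} prove, with absolute constants
  and for $y\geqslant(D_Lm^m)^{c_1}$, that the count for a single class
  $E$ equals
  \[
    \frac{\card(E)}{[L:K]}\bigl(\Li(y)-\vartheta\Li(y^\beta)\bigr)
    \Bigl(1+O\bigl(\mathrm{e}^{-c_2\log y/\log(D_Lm^m)}
      +\mathrm{e}^{-\sqrt{(c_2\log y)/m}}\,\bigr)\Bigr).
  \]
  Here, $\lvert\vartheta\rvert\leqslant1$, and the term with $\beta$ is
  present only if $\zeta_L$ has an exceptional real zero $\beta$. For
  large regular $Q$, one has $D_Lm^m\leqslant Q^2$ and
  $y^\beta\leqslant\mathrm{e}^{-c'A}y$. It now suffices to fix a large
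  $A$ and to let $\cQ$ consist of all sufficiently large regular $Q$.
\end{proof}

The last ingredient measures the overlap of residue classes modulo
shifted primes. It is a variant of an estimate of Murty and Murty
\cite{MM}.

\begin{lemma}\label{lem:gcd}
  One has $\sum_{p,p'\leqslant y}\gcd(p-1,p'-1)\ll y^2/\log y$, where
  the sum runs over primes.
\end{lemma}

\begin{proof}
  The terms with $p=p'$ contribute at most $y\,\pi(y)$. Write $\delta$
  for the gcd and $\psi(n)=n/\varphi(n)$, and recall that every fixed
  power of $\psi$ has bounded mean. By the Brun--Titchmarsh inequality,
  the terms with $\delta\leqslant\sqrt y$ contribute
  \[
     \ll\, \frac{y^2}{\log^2y}\sum_{\delta\leqslant\sqrt y}
     \frac{\psi(\delta)^2}{\delta}\,\ll\,\frac{y^2}{\log y}.
  \]
  In the remaining terms, we may assume $p=a\delta+1$ and
  $p'=b\delta+1$ with $1\leqslant b<a<\sqrt y$ and
  $\delta\leqslant y/a$. For fixed $a$ and $b$, the upper bound sieve
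  \cite[Thm.~2.3]{HR} leaves
  $O\bigl(\psi(a)^2\psi(b)^2\psi(a-b)^2\,y/(a\log^2y)\bigr)$ values of
  $\delta$. Since $\sum_{b<a}\psi(b)^2\psi(a-b)^2\ll a$ by the
  Cauchy--Schwarz inequality, these terms contribute
  $\ll y^2(\log y)^{-2}\sum_{a<\sqrt y}\psi(a)^2/a\ll y^2/\log y$.
\end{proof}

\section{Squares in a recurrence as guiding example}\label{sec:example}

Before the proofs, we describe the method informally for the sequence
\[
   u(n)\,=\,(4+7\ii)^n+(4-7\ii)^n+7\,(8-\ii)^n+7\,(8+\ii)^n ,
\]
whose terms with $n\geqslant0$ are integers. All four characteristic
roots have modulus $\sqrt{65}$. At each prime of $k=\QQ(\ii)$ above $5$
or $13$, two of them are units and two have valuation one. So, there is
no dominant root at any place. With $\pi=2+\ii$ and $\rho=3+2\ii$, one
finds
\[
   u(n)=U(\alpha^n), \qquad U=t_1(1+7t_2+7t_3+t_2t_3), \qquad
   \alpha=(\bar\pi\bar\rho,\,\pi/\bar\pi,\,\rho/\bar\rho).
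\]
The entries of $\alpha$ are multiplicatively independent, and $X^2-U$ is
stable because $U(t^e)$ has simple zeros as a polynomial in $t_2$. For a
suitable $S$, the window $W$ consists of the $x\in\Zh$ such that $u(x)$
is a square modulo all primes $p\equiv1 \bmod 4$ other than $5$ and
$13$. Since $u(0)=16$, any finite set of primes leaves a whole
progression of candidates.

Zannier's method starts from a point $\zeta\in\mu_\ell^3$ such that
$U(\zeta)$ is not a square in $k_\ell$. For a positive proportion of the
primes of $k_\ell$, with norm $p$ say, $U(\zeta)$ is a non-residue and
$\alpha^{(p-1)/\ell}$ reduces to $\zeta$. The class of $(p-1)/\ell$
modulo $p-1$ then misses $W$. The measures of these classes have a
divergent sum, but the classes overlap heavily. Indeed, by a theorem of
Erd\H{o}s and Wagstaff \cite{EW}, the measure of the union of those with
$p>y$ tends to $0$ as $y\to\infty$.

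We therefore replace $\zeta$ by $\alpha^j\zeta$ with
$1\leqslant j\leqslant J$, which shifts the class by $j$. Two
requirements now compete. The relevant fields have discriminants of size
$\mathrm{e}^{O(J)}$, so Lemma~\ref{lem:Cheb} supplies primes up to $y$
only when $J\ll\log y$. On the other hand, Lemma~\ref{lem:gcd} controls
the overlaps only when $J\gg\log y$. Both hold when $J$ is a small
multiple of $\log y$. The resulting $L^2$-bound is a large constant,
but its size is irrelevant for Fact~\ref{fact:window}(3).

\section{Measure of the window}\label{sec:measure}

We keep the notation of Section~\ref{sec:prelim}. The first step is to
find bad torsion translates of \emph{every} base point, with one common
order $\ell$.

\begin{lemma}\label{lem:torsion}
  Let $f$ be stable of degree $d$, and let $B\geqslant1$. There are
  positive integers $\ell$ and $M$, with $\ell$ coprime to $B$, such
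  that the following holds for every $g$-tuple $\xi$ of $S$-units. For
  at least $\ell^g/(2\,d!)$ points $\zeta\in\mu_\ell^g$, there is a
  $\tau\in\{1,\dots,M\}$ such that $f(\tau,\xi\zeta,X)$ is deranged over
  $k_\ell$.
\end{lemma}

\begin{proof}
  For a prime $p\mid B$, the $w\in\cP$ with $p^i\mid p_w-1$ have density
  $1/[k_{p^i}:k]$, which tends to $0$ as $i\to\infty$. Hence, there is
  an integer $b$ such that $p_w-1=b\ell$ with $\ell$ coprime to $B$ for
  infinitely many $w\in\cP$. These $w$ split completely in $k_b$ and in
  the corresponding field $k_\ell$.

  Let $\cG$ be the Galois group of $f$. By stability, adjoining
  $t^{1/b}$ and the roots of $f$ to $k_b(s,t)$ gives a regular Galois
  extension with group $\cG\times\mu_b^g$. It defines a geometrically
  irreducible \'etale cover of the open subset of
  $\mathbb{A}^1\times\mathbb{G}_{\mathrm m}^g$ where the discriminant of
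  $f$ is non-zero. We apply Chebotarev's theorem for the reductions of
  this fixed cover \cite[Lemma~1.2]{Ekedahl}. For large $w$ as above,
  it states that a conjugacy class $E\times\{\omega\}$ is the Frobenius
  class of
  \[
     \frac{\card(E)}{\card(\cG)\,b^g}\;p_w^{\,g+1}
     +O\bigl(p_w^{\,g+1/2}\bigr)
  \]
  points $(\tau,\eta)\in\FF_w\times(\FF_w^\times)^g$. The second
  component of the Frobenius class at $(\tau,\eta)$ is $\eta^\ell$.
  Prescribing it thus confines $\eta$ to one coset of
  $\mu_\ell(\FF_w)^g$, and all cosets arise in this way.

  Take for $E$ a class of derangements, and fix a sufficiently large
  $w$. For each coset, at least $p_w\ell^g/(2\,d!)$ pairs $(\tau,\eta)$
  with $\eta$ in that coset make $f(\tau,\eta,X)$ deranged over $\FF_w$.
  So, at least $\ell^g/(2\,d!)$ points $\eta$ of the coset of $\xi$
  admit such a $\tau$. Reduction at a prime of $k_\ell$ above $w$
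  identifies $\mu_\ell$ with $\mu_\ell(\FF_w)$, and the claim follows
  with $M=p_w$.
\end{proof}

The essential feature of the next bound is that it depends on $d$ only.

\begin{prop}\label{prop:deficit}
  Let $f$ be stable of degree $d$, and let
  $\alpha_1,\dots,\alpha_g\in k^\times$ be multiplicatively independent.
  Then $W=W(f,\alpha)$ satisfies
  $\theta(W)\leqslant1-\frac{1}{8\,(d!)^3}$.
\end{prop}

\begin{proof}
  Take $\ell$ and $M$ from Lemma~\ref{lem:torsion}, with $\ell$ coprime
  to $d!$ and to the integer $B$ of Fact~\ref{fact:Kummer}, and put
  $K=k_\ell$. Implied constants may depend on all these data, but not on
  the parameters $j$ and $Q$ below.

  For $j\geqslant1$, let $Z_j\subseteq\mu_\ell^g$ be the set of points
  that Lemma~\ref{lem:torsion} provides for $\xi=\alpha^j$. For each
  $\zeta\in Z_j$, fix $\tau\in\{1,\dots,M\}$ such that
  $h_{j,\zeta}=f(\tau,\alpha^j\zeta,X)$ is deranged over $K$. Let
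  $L_{j,\zeta}$ be the compositum of its splitting field with
  $K(\alpha^{1/\ell})$. The two fields have coprime degrees over $K$, so
  \begin{equation}\label{eq:product}
     \Gal(L_{j,\zeta}/K)\,\simeq\,\Gal(h_{j,\zeta}/K)\times\mu_\ell^g ,
  \end{equation}
  and $[L_{j,\zeta}:\QQ]\leqslant N:=[K:\QQ]\,d!\,\ell^g$. The
  discriminant of $h_{j,\zeta}$ is a non-zero $S$-integer of logarithmic
  height $O(j)$. Hence, the product of the rational primes that ramify
  in $L_{j,\zeta}$ is $\mathrm{e}^{O(j)}$. For a field $L$ of degree $m$
  in which precisely the primes of a set $P$ ramify, one has
  \[
     \log D_L \,\leqslant\, m\sum_{p\in P}\log p+m\card(P)\log m ;
  \]
  see \cite[Sec.~1]{Serre}. Consequently,
  $\log D_{L_{j,\zeta}}\leqslant\kappa j$ with a constant $\kappa>0$.
  With $A$ and $\cQ$ from Lemma~\ref{lem:Cheb}, we let $Q\in\cQ$ be
  large and set
  \[
     y\,=\,Q^A \qquad\text{and}\qquad J\,=\,\lfloor\kappa^{-1}\log Q\rfloor .
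  \]
  Then $J\asymp\log y$, and Lemma~\ref{lem:Cheb} applies to all
  $L_{j,\zeta}/K$ with $j\leqslant J$.

  Let $V$ be the set of primes $v$ of $K$ whose norm is a rational prime
  $p_v\in(p_0,y]$. Here, the constant $p_0$ is chosen so large that no
  $v\in V$ divides $\ell$ or lies above $S$, and that the lower bound in
  Fact~\ref{fact:curve}, with $D=1+\deg_s f$, is at least $p/(2\,d!)$
  for $p>p_0$. Each $v\in V$ lies above a prime in $\cP$ with the same
  residue field, and $\ell\mid p_v-1$. The prime ideal theorem gives
  $\card(V)\sim\Li(y)$. For $v\in V$ and $1\leqslant j\leqslant J$,
  consider the cell
  \[
     R_{v,j}\,=\,j+\frac{p_v-1}{\ell}+(p_v-1)\,\Zh .
  \]

  Call $(v,j)$ \emph{good} if there is a $\zeta\in Z_j$ such that
  $\alpha^{(p_v-1)/\ell}\equiv\zeta \bmod v$ and the reduction of
  $h_{j,\zeta}$ at $v$ is deranged. For $x\in R_{v,j}$, we then have
  $\alpha^x=\alpha^j\zeta$ in $\FF_v$, while $x \bmod p_v$ is uniformly
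  distributed on $R_{v,j}$. Fact~\ref{fact:curve}, applied to the
  reduction of $f(s,\alpha^j\zeta,X)$, shows that
  \begin{equation}\label{eq:good}
     \theta(R_{v,j}\setminus W)\,\geqslant\,\frac{\theta(R_{v,j})}{2\,d!}
     \qquad\text{for every good pair } (v,j).
  \end{equation}

  To count the good pairs, fix $j\leqslant J$ and $\zeta\in Z_j$. The
  elements of the group \eqref{eq:product} whose first component is a
  derangement and whose second component is $\zeta$ form a union of
  classes, of relative size at least $1/(d!\,\ell^g)$. A prime $v\in V$
  with its Frobenius class in this set makes $(v,j)$ good, unless it
  divides the discriminant of $h_{j,\zeta}$. This excludes $O(J)$
  primes, and only $O(\sqrt y\,)$ primes of norm at most $y$ lie outside
  $V$. By Lemma~\ref{lem:Cheb}, at least $\card(V)/(2\,d!\,\ell^g)$
  primes remain when $Q$ is large. Different $\zeta$ yield disjoint sets
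  of primes, since $\mu_\ell$ injects into $\FF_v^\times$. Summing over
  $\zeta\in Z_j$ and over $j$, we see that the good pairs make up a
  proportion of at least $1/(2\,d!)^2$ of all pairs.

  Now, define
  \[
     F_Q\,=\,\frac{1}{J\card(V)}\sum_{v\in V}\sum_{j=1}^{J}\,
     (p_v-1)\,1_{R_{v,j}} .
  \]
  This function is non-negative and has integral $1$. Our count and
  Eq.~\eqref{eq:good} give
  \begin{equation}\label{eq:mass}
     \int_W F_Q\dd\theta\,\leqslant\,1-\frac{1}{(2\,d!)^3}.
  \end{equation}
  It remains to check the two hypotheses of Fact~\ref{fact:window}(3),
  as $Q\to\infty$ along a sequence in $\cQ$.

  First, let $C$ be a coset of $q\Zh$ and $\delta=\gcd(q,p_v-1)$. The
  number $(p_v-1)\,\theta(C\cap R_{v,j})$ equals $\delta/q$ for $j$ in
  one residue class modulo $\delta$, and vanishes otherwise. Therefore,
  \[
     \biggl|\int_C F_Q\dd\theta-\frac1q\biggr|\,\leqslant\,\frac1J
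     \;\longrightarrow\;0 .
  \]
  Second, let $v,v'\in V$ and $\delta=\gcd(p_v-1,p_{v'}-1)$. For fixed
  $j$, the number
  $(p_v-1)(p_{v'}-1)\,\theta(R_{v,j}\cap R_{v',j'})$ equals $\delta$ for
  at most $J/\delta+1$ values of $j'$, and vanishes otherwise. At most
  $[K:\QQ]$ primes in $V$ share their norm, so Lemma~\ref{lem:gcd}
  yields
  \[
     \|F_Q\|_2^2\,\leqslant\,1+\frac{1}{J\card(V)^2}
     \sum_{v,v'\in V}\gcd(p_v-1,p_{v'}-1)
     \,=\,1+O\Bigl(\frac{\log y}{J}\Bigr)\,=\,O(1).
  \]
  The left-hand side of Eq.~\eqref{eq:mass} thus converges to
  $\theta(W)$, which proves the claim.
\end{proof}

\begin{theorem}\label{thm:window}
  If $f$ is stable and $\alpha_1,\dots,\alpha_g\in k^\times$ are
  multiplicatively independent, the window $W(f,\alpha)$ has measure
  zero.
\end{theorem}

\begin{proof}
  Let $C=a+q\Zh$ with $a\in\ZZ$ be a cell, and put
  $\tilde f=f(a+qs,\alpha^at,X)$. This polynomial is stable of the same
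  degree $d$, and the entries of $\alpha^q$ are multiplicatively
  independent. With the same set $S$, one has
  \[
     W(f,\alpha)\cap C\,=\,a+q\,W(\tilde f,\alpha^q).
  \]
  By Proposition~\ref{prop:deficit}, the relative measure of
  $W(f,\alpha)$ in every cell is at most $1-1/(8\,(d!)^3)$, and
  Fact~\ref{fact:window}(2) applies.
\end{proof}

\section{Roots, factors and linear recurrences}\label{sec:recurrences}

Let $\alpha_1,\dots,\alpha_g\in\Qb^\times$ be multiplicatively
independent, and fix a compatible system of roots $\alpha^{1/e}$. For
$n\in\ZZ$, the assignment $s\mapsto n$, $t^{1/e}\mapsto(\alpha^{1/e})^n$
defines a homomorphism $\cR\to\Qb$. We write $f_n$ for the image of
$f\in\cR[X]$.

\begin{theorem}\label{thm:roots}
  Let $f\in\cR[X]$ be monic of degree $d$, and let $k$ be a number
  field.
  \begin{itemize}
  \item[$(1)$] If $f$ has no root in $\cR$, the set of $n$ for which
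    $f_n$ has a root in $k$ is null.
  \item[$(2)$] If $f$ is irreducible over $\Omega$, the set of $n$ for
    which $f_n$ has a monic factor in $k[X]$ of degree strictly between
    $0$ and $d$ is null.
  \end{itemize}
\end{theorem}

\begin{proof}
  The monic factors of $f$ over $\Omega$ lie in $\cR[X]$, and a finite
  union of null sets is null. For (1), we may thus assume that $f$ is
  irreducible over $\Omega$ with $d\geqslant2$. We may also enlarge $k$.
  For suitable $k$ and $e$, the coefficients of $f$ lie in
  $k[s,t^{\pm1/e}]$, its Galois group over $k(s,t^{1/e})$ equals that
  over $\Omega$, and $\alpha^{1/e}\in k^g$. After renaming $t^{1/e}$ and
  $\alpha^{1/e}$ as $t$ and $\alpha$, the polynomial $f$ is stable. The
  set in question now lies in $W(f,\alpha)$, so it is null by
  Theorem~\ref{thm:window} and Fact~\ref{fact:window}(1).

  For (2), let $x_1,\dots,x_d$ be the roots of $f$. For each non-empty
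  proper subset $I$ of $\{1,\dots,d\}$, some coefficient $c_I$ of
  $\prod_{i\in I}(X-x_i)$ lies outside $\Omega$. Its minimal polynomial
  $f^I$ over $\Omega$ belongs to $\cR[X]$ and has no root in $\cR$.
  Given $n$, extend the homomorphism $\cR\to\Qb$ to the integral
  extension $\cR[x_1,\dots,x_d]$. A factor of $f_n$ as in (2) is the
  image of one of the above products. The image of the corresponding
  $c_I$ is then a root of $(f^I)_n$ in $k$, and (1) applies.
\end{proof}

This answers the question from the introduction.

\begin{coro}\label{coro:HIT}
  Let $\alpha_1,\dots,\alpha_g\in k^\times$ be multiplicatively
  independent. Let $f\in k[s,t,X]$ have positive degree in $X$, and
  assume that $f(s,t^e,X)$ is irreducible over $\Qb(s,t)$ for all
  $e\geqslant1$. Then $f(n,\alpha^n,X)$ is irreducible over $k$ for all
  $n\in\ZZ$ outside a set of Banach density zero.
\end{coro}

\begin{proof}
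  Let $d$ be the degree of $f$ in $X$, with leading coefficient
  $c(s,t)$. By the Skolem--Mahler--Lech theorem, the non-degenerate
  recurrence $c(n,\alpha^n)$ has only finitely many zeros. Now, apply
  Theorem~\ref{thm:roots}(2) to $c^{\,d-1}f(s,t,X/c)$.
\end{proof}

By a \emph{linear recurrence over $k$}, we mean a function
$u\colon\ZZ\to k$ of the form $u(n)=\sum_iP_i(n)\lambda_i^n$, with
finitely many $P_i\in\Qb[s]$ and characteristic roots
$\lambda_i\in\Qb^\times$. Multiple roots and degenerate sequences are
permitted.

\begin{theorem}\label{thm:recurrence}
  Let $u_1,\dots,u_d$ be linear recurrences over a number field $k$, and
  let $T$ be the set of $n\in\ZZ$ for which
  \begin{equation}\label{eq:monic}
     X^d+u_1(n)X^{d-1}+\dots+u_d(n)\,=\,0
  \end{equation}
  has a solution in $k$. Then $T$ is the union of a set of Banach
  density zero and finitely many progressions $a+q\ZZ$, possibly none.
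  For each of these progressions, there is a linear recurrence $z$ over
  $k$ such that $z(m)$ solves Eq.~\eqref{eq:monic} with $n=a+qm$, for
  all $m\in\ZZ$.
\end{theorem}

\begin{proof}
  Let $\varLambda$ be the multiplicative group generated by $2$ and all
  characteristic roots, and let $e$ be the order of its torsion
  subgroup. The $e$th powers in $\varLambda$ form a free Abelian group,
  with basis $\alpha_1,\dots,\alpha_g$ say. It suffices to treat each
  residue class $n=a+em$ separately. On it, the polynomial in
  Eq.~\eqref{eq:monic} equals $f_m$ for some monic $f\in\cR[X]$. Write
  \[
     f\,=\,f^*\prod_i(X-Y_i),
  \]
  with $Y_i\in\cR$ and a monic $f^*\in\cR[X]$ without roots in $\cR$. By
  Theorem~\ref{thm:roots}(1), the set of $m$ for which $f^*_m$ has a
  root in $k$ is null.

  The image $z_i(m)$ of $Y_i$ is a linear recurrence over some finite
  Galois extension $k'$ of $k$. The set $\{m\mid z_i(m)\in k\}$ is the
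  common zero set of the recurrences $\sigma z_i-z_i$ with
  $\sigma\in\Gal(k'/k)$. By the Skolem--Mahler--Lech theorem, it
  consists of finitely many progressions and a finite set. On each of
  these progressions, $z_i$ is a linear recurrence over $k$ that solves
  the equation.
\end{proof}

The equation $X^d=u(n)$ gives the density version of Pisot's conjecture.

\begin{coro}\label{coro:Pisot}
  Let $u$ be a linear recurrence over a number field $k$, and suppose
  that $u(n)$ is a $d$th power in $k$ for a set of indices of positive
  upper Banach density. Then there are integers $a$ and $q\geqslant1$
  and a linear recurrence $z$ over $k$ with $u(a+qm)=z(m)^d$ for all
  $m\in\ZZ$. \qed
\end{coro}

\begin{remark}
  The set $T$ of Theorem~\ref{thm:recurrence} has a rational density,
  which exists uniformly over intervals. In the example of
  Section~\ref{sec:example}, Theorem~\ref{thm:window} shows that the
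  indices of the squares have Banach density zero. Our argument gives no
  rate of convergence, and it does not prove the expected finiteness of
  the exceptional sets. \exend
\end{remark}

\section{Application to independent exponents}\label{sec:split}

When each variable has its own exponent, the same reduction to a uniform
deficit in cells applies. The deficit can then be produced by a single
prime, one coordinate at a time, which is why GRH can be dispensed with.
The variable $s$ is omitted in this section.

\begin{theorem}\label{thm:split}
  Let $a_1,\dots,a_g$ be integers with $\lvert a_i\rvert\geqslant2$. Let
  $f\in k[t,X]$ have positive degree in $X$, and assume that $f(t^e,X)$
  is irreducible over $\Qb(t)$ for all $e\geqslant1$. Then
  $f(a_1^{n_1},\dots,a_g^{n_g},X)$ is irreducible over $k$ for all
  $(n_1,\dots,n_g)\in\ZZ^g$ outside a set of Banach density zero.
\end{theorem}

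\begin{proof}
  The leading coefficient vanishes at $O(N^{g-1})$ points of any cube of
  side length $N$, so we may take $f$ monic. Both reductions in the
  proof of Theorem~\ref{thm:roots} apply equally to the homomorphisms
  $t_i^{1/e}\mapsto(a_i^{1/e})^{n_i}$. We are left with a stable $f$, of
  degree $d$ say, and with $\alpha_i\in k^\times$, each of which has a
  positive power that is an integer larger than $1$. Define
  $W\subseteq\Zh^g$ as in Eq.~\eqref{eq:window}, now with
  $\alpha^x=(\alpha_1^{x_1},\dots,\alpha_g^{x_g})$. We have to show that
  $\theta(W)=0$. Our hypotheses survive the passage to a cell, as in the
  proof of Theorem~\ref{thm:window}. By Fact~\ref{fact:window}(2), it is
  thus enough to prove
  \begin{equation}\label{eq:split}
     \theta(W)\,\leqslant\,1-(2\,d!)^{-g}.
  \end{equation}
  After scaling $X$ by a monomial, we may assume $f\in k[t][X]$.

  We first find one $n\in\ZZ^g$ such that $f(\alpha^n,X)$ is deranged
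  over $k$. Apply Lemma~\ref{lem:torsion} with $\xi=(1,\dots,1)$, and
  with $\ell$ coprime to $d!\,g!$ and to the integers that
  Fact~\ref{fact:Kummer} attaches to the individual $\alpha_i$. It gives
  a $\zeta\in\mu_\ell^g$ with $f(\zeta,X)$ deranged over $k_\ell$. Each
  character
  $\chi_i\colon\sigma\mapsto\sigma(\alpha_i^{1/\ell})/\alpha_i^{1/\ell}$
  maps the Abelian group $\Gal(k_\ell(\alpha^{1/\ell})/k_\ell)$ onto
  $\mu_\ell$. For a prime $p\mid\ell$, the elements of its $p$-primary
  part whose image under $\chi_i$ is not of maximal order form a
  subgroup of index $p>g$. As $g$ such subgroups cannot cover that part,
  there is a $\sigma$ such that all $\chi_i(\sigma)$ have order $\ell$.

  The splitting field of $f(\zeta,X)$ has degree coprime to $\ell$. By
  Chebotarev's theorem, there is thus a large prime $v$ of $k_\ell$, of
  degree one, with Frobenius element $\sigma$ in the Kummer extension
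  and with $f(\zeta,X)$ deranged modulo $v$. The group generated by each
  $\alpha_i$ in $\FF_v^\times$ then contains $\mu_\ell$. So,
  $\alpha^n\equiv\zeta\bmod v$ for some $n\in\ZZ^g$, and this $n$ has
  the required property.

  By Chebotarev's theorem again, $f(\alpha^n,X)$ is deranged modulo a
  set of primes $v\in\cP$ of positive density. Erd\H{o}s and Murty
  \cite{EM} proved that an integer $a\geqslant2$ has order at least
  $p^{1/2+\varepsilon(p)}$ modulo almost all primes $p$, for any given
  function $\varepsilon(p)\to0$. We can therefore choose such a $v$,
  with $p=p_v$ arbitrarily large, for which all groups
  $\varGamma_i=\langle\alpha_i\rangle\subseteq\FF_v^\times$ have at
  least $\sqrt p\,\log p$ elements.

  Call $\eta\in\varGamma_1\times\dots\times\varGamma_g$ deranged if
  $f(\eta,X)$ is. Given such a point and an index $i$, let
  $m\leqslant\sqrt p/\log p$ be the index of $\varGamma_i$ in
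  $\FF_v^\times$. Fact~\ref{fact:curve} shows that
  \[
     f(\eta_1,\dots,\eta_i\tau^m,\dots,\eta_g,X),
  \]
  which is deranged for $\tau=1$, is deranged for at least
  $p/d!-O(p/\log p)$ values of $\tau\in\FF_v^\times$. The map
  $\tau\mapsto\eta_i\tau^m$ onto $\varGamma_i$ has fibres of equal size.
  For large $p$, the $i$th coordinate of $\eta$ can thus be replaced by
  at least $\card(\varGamma_i)/(2\,d!)$ elements of $\varGamma_i$
  without losing the property. Starting from $\alpha^n$ and doing this
  for $i=1,\dots,g$ in turn, we find that a proportion of at least
  $(2\,d!)^{-g}$ of $\varGamma_1\times\dots\times\varGamma_g$ is
  deranged. Since $x\mapsto\alpha^x$ maps $\theta$ to the uniform
  distribution on this group, Eq.~\eqref{eq:split} follows.
\end{proof}

\begin{remark}
  Corollary~\ref{coro:HIT} and Theorem~\ref{thm:split} cover the cyclic
  Zariski dense subgroups of $\mathbb{G}_{\mathrm m}^g(k)$ and the
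  groups $a_1^{\ZZ}\times\dots\times a_g^{\ZZ}$. We do not obtain the
  analogous statement for an arbitrary Zariski dense subgroup of rank
  $r\geqslant2$. There, the cells from Proposition~\ref{prop:deficit}
  have measure about $p^{-r}$, and logarithmically many translates per
  prime no longer suffice. \exend
\end{remark}

\end{document}
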